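\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\QED}{{\hfill\qed}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pline}{{\mathbb P}^1}
\newcommand{\cx}{\mathcal X}
\newcommand{\cg}{\mathcal G}
\newcommand{\ct}{\mathcal T}
\newcommand{\co}{\mathcal O}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}
\title{Branched Coverings of the Sphere by a Prescribed Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A branched covering of the sphere with distinct critical values, and with
enough repetitions among its ramification indices, can be made holomorphic
for every complex structure on its source. As a consequence, every complex
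curve of genus $g\geq2$ has a function with only triple ramification, in each
degree $d\geq 14g-3$. The index three can be replaced by any other.
\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be a closed oriented surface of genus $g\geq2$ and let
$f:S\to\pline$ be a branched covering of degree $d$. By the Riemann existence
theorem, $f$ is holomorphic for some complex structure on $S$. Moving the
critical values changes this structure, and one may ask which curves are
obtained in this way.

Call $f$ \textit{pure} if each fibre contains at most one critical point. The
ramification indices $e_1,\dots,e_n\geq 2$ of the critical points satisfy
\begin{equation}\label{rh}
\sum_{1\leq i\leq n}(e_i-1)=2d+2g-2 .
\end{equation}
For $e_1=\dots=e_n=2$ the answer is classical: every curve of genus $g$ has
such a function in each degree $d\geq g+1$, see \cite{fulton}.

The next case, $e_1=\dots=e_n=3$, is related to alternating monodromy groups
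and to theta characteristics \cite{serre}, \cite{fried}. Fried, Klassen and
Kopeliovich \cite{fkk} treated the general curve of genus one. Schr\"oer
\cite{schroer} proved that the curves having a function with only triple
ramification depend on at least $\max(2g-3,g)$ moduli. Magaard and V\"olklein
\cite{mv} showed that the general curve of genus $g\geq3$ is among them, and
the functions of degree $2g+1$ on the general curve were counted in
\cite{fmnp}. For an arbitrary curve, Artebani and Pirola \cite{ap} constructed
functions of degree $d\geq 12g+4$ with alternating monodromy, allowing higher
ramification. To my knowledge it has remained open whether \textit{every}
curve has a function with only triple ramification. The following theorem
settles this problem, together with its analogue for every other index.

\begin{theorem}\label{main}
Let $f:S\to\pline$ be a pure branched covering with $n$ critical points, whose
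ramification indices take $k$ distinct values. Suppose that
\begin{equation}\label{bound}
n\geq 15g+k-5 .
\end{equation}
Then for every compact Riemann surface $X$ and every homeomorphism
$\varphi:X\to S$ there are a homeomorphism $\varphi'$ isotopic to $\varphi$
and a homeomorphism $\psi$ of $\pline$ such that $\psi\circ f\circ\varphi'$ is
holomorphic. Up to M\"obius transformations, the functions on $X$ that are
topologically equivalent to $f$ form a family of pure dimension $n-3g$.
\end{theorem}

Here and below, homeomorphisms preserve the orientation. Counting parameters
shows that $n\geq3g$ is necessary even for the general curve. In the case
$k=1$ one obtains

\begin{theorem}\label{triple}
Let $X$ be a compact Riemann surface of genus $g\geq2$.\\
(i) Let $b\geq2$ and $n\geq15g-4$ be integers with $n(b-1)$ even. Then there is
a pure holomorphic map $X\to\pline$ with exactly $n$ critical points, all of
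index $b$.\\
(ii) For every $d\geq14g-3$ and every theta characteristic $\theta$ on $X$
there is a pure holomorphic map $h:X\to\pline$ of degree $d$, all of whose
critical points $x_i$ have index $3$, such that
$\theta\simeq\co_X(\sum x_i)\otimes h^*\co(-1)$. Its monodromy group is $A_d$.
\end{theorem}

When the general curve specializes to $X$, a function specializes to a pencil
on $X$, but its critical points may merge and base points may appear. If this
happened to all the functions of a given type, then $X$ would carry a family of
pencils of more than the expected dimension. The excess is detected by a
quadratic differential (Section~\ref{pencils}). We show that this differential
must vanish wherever two critical points of the same index collide
(Section~\ref{collision}), and then produce more collisions than it can
accommodate (Section~\ref{fixed}).

\section{Pencils}\label{pencils}
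Let $X$ be a compact Riemann surface of genus $g\geq2$ with canonical bundle
$K$. A \textit{pencil} of degree $d$ is a two-dimensional space $V$ of sections
of a line bundle $L$ of degree $d$. Base points are allowed. The pencils form a
projective scheme $G^1_d(X)$, see \cite[Ch.~IV]{acgh}. A basis $s,t$ of $V$
gives a non-constant function $h=s/t$, which we call a \textit{function of
$V$}, and a Wronskian $t\,ds-s\,dt\in H^0(K\otimes L^2)$.

Let $a<a'$ be the two orders of vanishing at $y\in X$ of the non-zero elements
of $V$. Then $a$ is the multiplicity of $y$ in the base divisor, $a'-a$ is the
local degree of $h$ at $y$, and the Wronskian vanishes at $y$ to the order
$a+a'-1$.

\medskip\noindent\textbf{Conventions.}
We fix integers $d$ and $e_1,\dots,e_n\geq2$ satisfying (\ref{rh}), and denote
by $k$ the number of distinct values among the $e_i$. Quadratic differentials
are holomorphic. Recall that $\dim H^0(K^2)=3g-3$.

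\medskip\noindent\textbf{Definition.}
Let $P(X)\subset G^1_d(X)\times X^n$ be the set of points $(V,x_1,\dots,x_n)$
such that\\
(a) the divisor of the Wronskian of $V$ is $\sum(e_i-1)x_i$;\\
(b) for each $i$, some non-zero element of $V$ vanishes at $x_i$ to order at
least $e_i$.

\medskip
The points $x_i$ need not be distinct. Both conditions are Zariski closed, also
when $X$ varies in a smooth family. They hold for the pencil and the critical
points of a function of degree $d$ with ramification indices $e_1,\dots,e_n$.
The next lemma is standard, cf.\ \cite{eh}.

\begin{lemma}\label{wronski}
(i) Let $(V,x)\in P(X)$ and suppose that $x_i\neq x_j$ for all $j\neq i$. Then
$x_i$ is not a base point of $V$, and the functions of $V$ have local degree
$e_i$ at $x_i$.\\
(ii) The projection $P(X)\to X^n$ has finite fibres.
\end{lemma}

\begin{proof}
At $x_i$ one has $a+a'=e_i$ by (a) and $a'\geq e_i$ by (b). This gives (i).
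By (a), the point $x\in X^n$ determines $K\otimes L^2$, so there are finitely
many possibilities for $L$. For each of them the Wronskian defines a morphism
from the Grassmannian of planes in $H^0(L)$ to $|K\otimes L^2|$. This morphism
is linear in the Pl\"ucker coordinates, so it contracts no curve. This gives
(ii).
\end{proof}

\subsection{Residues.}
Let $h$ be a function of $V$. The meromorphic vector fields
\begin{equation}\label{fields}
1/dh,\qquad h/dh,\qquad h^2/dh
\end{equation}
span a three-dimensional space which depends only on $V$. We say that a
quadratic differential $q$ \textit{has no residue at $y$} with respect to $V$
(or $h$) if $\Res_y(qw)=0$ for all $w$ in this space. If $h(y)\neq\infty$, then
$(h-h(y))/dh$ is holomorphic at $y$, so the condition reduces to the single
equation $\Res_y(q/dh)=0$.

The following is a form of the classical variational formula of Schiffer and
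Rauch, cf.\ \cite{rauch}.

\begin{lemma}\label{variation}
Let $h_\tau:X\to\pline$ be a holomorphic one-parameter family of non-constant
maps. Suppose that the critical points $y_1(\tau),\dots,y_m(\tau)$ are
distinct, move holomorphically and have constant indices, and that the critical
values $a_i(\tau):=h_\tau(y_i(\tau))$ are finite. Then
$$
\sum_{1\leq i\leq m}\dot a_i\,\Res_{y_i}(q/dh)=0
\qquad\mbox{for all } q\in H^0(K^2),
$$
where the dot denotes $\partial/\partial\tau$. If all $\dot a_i$ vanish, then
$\dot h=0$.
\end{lemma}

\begin{proof}
Since $\dot h$ is a holomorphic section of $h^*T_{\pline}$, the vector field
$\xi:=\dot h/dh$ is holomorphic outside the critical points. Near a critical
point of index $e$, write $h_\tau=a_i(\tau)+(z-y_i(\tau))^{e}u_\tau(z)$.
Differentiating in $\tau$ shows that $\xi-\dot a_i/dh$ is holomorphic at $y_i$.
The first claim is therefore the residue theorem for the $1$-form $q\xi$. If all
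$\dot a_i$ vanish, then $\xi$ is holomorphic on $X$, and $\xi=0$ because
$g\geq2$.
\end{proof}

At a critical point $y$ of index two, $q$ has no residue if and only if
$q(y)=0$. Thus a non-zero $q$ can be without residue at no more than $4g-4$
such points. For higher indices the condition involves the derivatives of $q$,
and this count is not available. It is recovered by letting the critical points
collide.

\section{The collision of two critical points}\label{collision}
Let $z$ be a local coordinate and let
$\sigma:=h'''/h'-\frac32(h''/h')^2$ be the Schwarzian derivative of $h$. At a
point $y$ where $h$ has local degree $r$ one has
$$
\sigma=\frac{1-r^2}{2(z-y)^2}+O\Bigl(\frac1{z-y}\Bigr).
$$
The functions $(h')^{-1/2}$ and $h\,(h')^{-1/2}$ solve
$v''+\frac12\sigma v=0$. Hence the coefficients of the fields (\ref{fields})
form a basis of solutions of the symmetric square
$$
D_\sigma w:=w'''+2\sigma w'+\sigma'w=0 .
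$$

\begin{lemma}\label{twopoints}
Let $s_\nu\to s$, $t_\nu\to t$ and $q_\nu\to q$ be locally uniformly convergent
sequences of holomorphic functions on a disc centred at $0$. Suppose that
$s't-st'$ has no zero other than $0$, and that for each $\nu$:\\
(i) $s_\nu$ and $t_\nu$ have no common zero;\\
(ii) $h_\nu:=s_\nu/t_\nu$ has exactly two critical points, both of a fixed
index $e\geq2$;\\
(iii) $q_\nu\,dz^2$ has no residue at these two points with respect to
$h_\nu$.\\
If both critical points tend to $0$, then $q(0)=0$.
\end{lemma}

\begin{proof}
Put $h:=s/t$, and let $a<a'$ be the orders of vanishing at $0$ of the non-zero
linear combinations of $s$ and $t$. By Hurwitz's theorem $a+a'-1=2(e-1)$.
Hence the local degree $r=a'-a$ of $h$ at $0$ is \textit{odd}. Put
$$
A:=2(1-e^2),\qquad B:=\tfrac12(1-r^2).
$$
Note that $A<0$ and $A+B<0$.

After translations tending to zero, we may assume that the critical points of
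$h_\nu$ are $\pm\epsilon_\nu$. The Schwarzian derivative of $h_\nu$ can then be
written as
$$
\sigma_\nu(z)=\frac{A\epsilon_\nu^2}{(z^2-\epsilon_\nu^2)^2}
+\frac{\beta_\nu(z)}{z^2-\epsilon_\nu^2}
$$
with $\beta_\nu$ holomorphic. On a fixed small circle around $0$, the functions
$\sigma_\nu$ converge uniformly to the Schwarzian derivative $\sigma_h$ of $h$.
By the maximum principle $\beta_\nu\to z^2\sigma_h$ uniformly inside this
circle, and the limit takes the value $B$ at $0$. Consequently, in the
coordinate $\zeta:=z/\epsilon_\nu$, the Schwarzian derivatives
$\epsilon_\nu^2\sigma_\nu(\epsilon_\nu\zeta)$ converge locally uniformly on
$\C\setminus\{\pm1\}$ to
$$
\sigma:=Au^{-2}+Bu^{-1},\qquad u:=\zeta^2-1 .
$$

Consider the punctured disc $0<|\zeta-1|<2$. Every solution $w$ of
$D_\sigma w=0$ is the limit of the solutions $w_\nu$ of the corresponding
equations for $h_\nu$ with the same initial data at $\zeta=2$. The $w_\nu$ are
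single-valued, and by (iii)
$$
\oint_{|\zeta-1|=1}q_\nu(\epsilon_\nu\zeta)\,w_\nu(\zeta)\,d\zeta=0 .
$$
So $w$ is single-valued on the punctured disc, and $q(0)R_0=0$, where
$$
R_j:=\oint_{|\zeta-1|=1}u^j\,w\,d\zeta .
$$

The moments $R_j$ satisfy a recurrence, of the kind known in quantum mechanics
as a hypervirial relation. Indeed, for $\eta:=\zeta u^j$ one has
\begin{align*}
\eta'&=(2j+1)u^j+2ju^{j-1},\\
\eta'''&=2j(4j^2-1)u^{j-1}+8j(j-1)(2j-1)u^{j-2}+8j(j-1)(j-2)u^{j-3},
\end{align*}
and $\zeta\sigma'=-2(u+1)(2Au^{-3}+Bu^{-2})$. The operator $D_\sigma$ is
formally skew-adjoint, so that $\oint w\,D_\sigma\eta\,d\zeta=0$. This reads
\begin{multline}\label{recurrence}
j(4j^2-r^2)R_{j-1}+(2j-1)\bigl(4j(j-1)+A+B\bigr)R_{j-2}\\
+4(j-1)\bigl((j-1)^2-e^2\bigr)R_{j-3}=0 .
\end{multline}

Suppose that $q(0)\neq0$. Then $R_0=0$. Since $A+B\neq0$, the case $j=1$ of
(\ref{recurrence}) gives $R_{-1}=0$. Since $r$ is odd, $4j^2-r^2$ never
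vanishes, and the cases $j=2,3,\dots$ give $R_j=0$ for all $j\geq0$. Now $u$ is
a local coordinate at $\zeta=1$, so the Laurent series of $w$ at this point has
no principal part.

Thus all solutions of $D_\sigma w=0$ are holomorphic at $\zeta=1$. The Wronskian
of three independent solutions is a non-zero constant, because $D_\sigma$ has no
term in $w''$. By Cramer's rule the coefficients of $D_\sigma$ are then
holomorphic at $\zeta=1$. This contradicts $A\neq0$.
\end{proof}

\section{Families of pencils on a fixed curve}\label{fixed}
In this section we assume (\ref{bound}), and $W\subset P(X)$ denotes an
irreducible closed subvariety with $\dim W\geq n-3g$.

\begin{lemma}\label{nodifferential}
Let $\alpha,\beta\in\{1,\dots,n\}$, and let $U\subset W$ be a non-empty Zariski
open set. Then there is a point $(V,x)\in U$ with the following property: if
$q\in H^0(K^2)$ has no residue with respect to $V$ at any point of
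$X\setminus\{x_\alpha,x_\beta\}$, then $q=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{wronski}(ii), the image of $W$ in $X^n$ has dimension at least
$n-3g$. Hence there is a set $I$ of $n-3g$ indices such that the projection
$W\to X^I$ is dominant. This projection is surjective since $W$ is complete.

By (\ref{bound}) the set $I\setminus\{\alpha,\beta\}$ has at least $12g+k-7$
elements. Form in it as many disjoint pairs $\{i,i'\}$ with $e_i=e_{i'}$ as
possible. At most $k$ elements are left over, so there are at least $6g-3$
pairs. Select exactly $6g-3$ of them.

Choose distinct points $p_1,\dots,p_{6g-3}\in X$ in general position, so that no
non-zero quadratic differential vanishes at $3g-3$ of them. By surjectivity
there is a point $(V^0,x^0)\in W$ at which both coordinates of the $j$th pair
are equal to $p_j$ for each $j$, and the other coordinates with index in $I$
differ from all the $p_j$. There are only $3g$ coordinates with index outside
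$I$. Hence, after renumbering, each of $p_1,\dots,p_{3g-3}$ occurs exactly twice
among $x^0_1,\dots,x^0_n$.

Take a sequence $(V^\nu,x^\nu)\in U$ converging to $(V^0,x^0)$, such that the
coordinates $x^\nu_i$, $i\in I$, are distinct for each $\nu$. If the lemma is
false, then for each $\nu$ there is a $q_\nu\neq0$ which has no residue with
respect to $V^\nu$ outside $\{x^\nu_\alpha,x^\nu_\beta\}$. After rescaling and
passing to a subsequence, $q_\nu\to q\neq0$.

Let $j\leq3g-3$, and take a small disc around $p_j$. For large $\nu$, this disc
contains the two coordinates of the $j$th pair and no other $x_i^\nu$. By (a)
and Lemma~\ref{wronski}(i), the pencil $V^\nu$ has no base point in the disc,
and its functions have exactly two critical points there, of the same index.
Trivializing a Poincar\'e bundle locally, we can represent bases of $V^\nu$ by
holomorphic functions on the disc converging to a basis of $V^0$.
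Lemma~\ref{twopoints} now gives $q(p_j)=0$. So $q$ vanishes at
$p_1,\dots,p_{3g-3}$, contrary to the choice of these points.
\end{proof}

\begin{proposition}\label{dimension}
One has $\dim W=n-3g$. At a general point $(V,x)$ of $W$ the $x_i$ are distinct,
$V$ has no base points, and the functions of $V$ are pure, with ramification
indices $e_1,\dots,e_n$.
\end{proposition}

\begin{proof}
Let $U\subset W$ be a non-empty smooth Zariski open set on which the following
data are constant: the coincidences among the $x_i$, the orders of vanishing of
$V$ at each $x_i$, and the coincidences among the values $h(x_i)$ of a function
$h$ of $V$. Let $y_1,\dots,y_c$ be the distinct points among the $x_i$. By (a)
they include all base points of $V$ and all critical points of $h$. Number them
so that the critical points are $y_1,\dots,y_m$.

Let $\widehat U\to U$ be the $\PGL_2$-bundle of triples $(V,x,h)$, where $h$ is
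a function of $V$. Consider the $\PGL_2$-equivariant morphism
$\Phi:\widehat U\to(\pline)^m\times X^{c-m}$ given by
$$
\Phi(V,x,h):=\bigl(h(y_1),\dots,h(y_m),\,y_{m+1},\dots,y_c\bigr).
$$
Along a holomorphic arc on which $\Phi$ is constant, $h$ is constant by
Lemma~\ref{variation}. So are the points $y_i$ and the base divisor, and hence
$V$. Thus $\Phi$ has finite fibres, and after shrinking $U$ it is an immersion.

At a point of $U$, choose $h$ with finite critical values and put
$$
R:H^0(K^2)\to\C^m,\qquad
R(q):=\bigl(\Res_{y_i}(q/dh)\bigr)_{1\leq i\leq m}.
$$
By Lemma~\ref{variation},
\begin{equation}\label{inclusion}
{\rm im}\,d\Phi\subset({\rm im}\,R)^{\perp}\times\C^{c-m},
\end{equation}
where $\perp$ refers to the standard bilinear form. By
Lemma~\ref{nodifferential} there is a point of $U$ at which $R$ is injective. At
this point (\ref{inclusion}) gives
$$
n-3g+3\leq\dim\widehat U\leq m-(3g-3)+(c-m)=c-3g+3 .
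$$
Since $c\leq n$, it follows that $c=n$ and $\dim W=n-3g$. By
Lemma~\ref{wronski}(i), on $U$ there are no base points, $m=n$, and the indices
are $e_1,\dots,e_n$. We may take $y_i=x_i$.

It remains to prove purity. Suppose that $h(x_\alpha)=h(x_\beta)$ on
$\widehat U$ for some $\alpha\neq\beta$. Take a point of $U$ given by
Lemma~\ref{nodifferential} for these two indices. There $R$ is injective, so
(\ref{inclusion}) is an equality by the dimension count just made. The vector
with entries $1$ and $-1$ in the places $\alpha$ and $\beta$, and $0$ elsewhere,
is orthogonal to ${\rm im}\,d\Phi$. Hence it equals $R(q)$ for some $q\neq0$.
This $q$ has no residue outside $\{x_\alpha,x_\beta\}$, a contradiction.
\end{proof}

\section{Coverings with a prescribed source}
Let $f$ be as in Theorem~\ref{main}. We recall the construction of its Hurwitz
space, see \cite{fulton}, \cite{fv}. Let $\Conf_n$ be the space of ordered
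$n$-tuples of distinct points of $\pline$, based at the critical values of $f$,
and let $\widetilde H$ be its universal covering. A path in $\Conf_n$ starting
at the base point extends to an isotopy $\psi_\tau$ of $\pline$ with
$\psi_0={\rm id}$. Pulling back the complex structure by $\psi_1\circ f$ defines
a holomorphic map
$$
\widetilde\mu:\widetilde H\to\ct(S)
$$
to the Teichm\"uller space of $S$. The first assertion of Theorem~\ref{main}
says that $\widetilde\mu$ is onto.

A deck transformation of $f$ fixes each of the $n>2g+2$ critical points, so it
is trivial. The loops for which $\psi_1$ lifts to a homeomorphism of $S$ form a
subgroup of finite index in $\pi_1(\Conf_n)$. The lift is unique and defines a
homomorphism $\rho$ from this subgroup to the mapping class group $\Mod(S)$,
with respect to which $\widetilde\mu$ is equivariant. Let
$\Gamma_3\subset\Mod(S)$ be the kernel of the action on $H_1(S,\Z/3)$. Put
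$\Pi:=\rho^{-1}(\Gamma_3)$ and $H:=\widetilde H/\Pi$. Then $H$ is a connected
finite \'etale covering of $\Conf_n$, and it carries an algebraic family of
coverings of $\pline$.

If $\Gamma$ is a subgroup of finite index in $\Gamma_3$ containing $\rho(\Pi)$,
then $M:=\ct(S)/\Gamma$ is a smooth irreducible quasi-projective variety of
dimension $3g-3$. It carries a universal curve $\cx\to M$, and $\widetilde\mu$
induces a morphism $\mu:H\to M$.

\begin{proposition}\label{onto}
For every such $\Gamma$ the morphism $\mu$ is surjective, and its fibres have
pure dimension $n-3g+3$.
\end{proposition}

\begin{proof}
Let $\cg\to M$ be the scheme of pencils of degree $d$ on the fibres of $\cx$,
that is, of lines in the fibres of the relative Abel--Jacobi map. It is proper
over $M$; see \cite[Ch.~XXI, \S3]{acg}, which applies \'etale locally on $M$.
Assigning to a covering its pencil and its critical points gives a morphism
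$$
\iota:H\to\cg\times_M\cx\times_M\dots\times_M\cx .
$$
Let $Z$ be the closure of $\iota(H)$. It is irreducible and proper over $M$. The
tuples of critical values of the points in a fibre of $\iota$ lie in one
$\PGL_2$-orbit. So these fibres have dimension at most $3$, and
$\dim Z\geq n-3$.

The fibre of $Z$ over a point $[X]\in M$ is contained in $P(X)$, and each of its
components has dimension at least $\dim Z-\dim M\geq n-3g$. By
Proposition~\ref{dimension}, each component has dimension exactly $n-3g$.
Therefore the image of $Z$ in $M$ has dimension $3g-3$. Being closed, it is all
of $M$. It also follows that the non-empty fibres of $\mu$ have dimension at
most $n-3g+3$, and hence pure dimension $n-3g+3$.

Now let $[X]\in M$ be arbitrary. By Proposition~\ref{dimension}, the fibre of
$Z$ over $[X]$ contains a point $(V,x)$ such that $V$ has no base points and a
function $h$ of $V$ has $n$ distinct critical values. Write $(V,x)$ as the limit
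of a sequence $\iota(h_\nu)$ with $h_\nu\in H$. Since $\PGL_2$ is connected,
composing $h_\nu$ with a M\"obius transformation gives again a point of $H$ with
the same image under $\iota$. So we may assume that the critical values of
$h_\nu$ converge in $\Conf_n$ to those of $h$. As $H\to\Conf_n$ is finite, a
subsequence of $h_\nu$ converges in $H$. Its limit is mapped by $\mu$ to $[X]$.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem 1.}
Apply Proposition~\ref{onto} first with $\Gamma=\Gamma_3$. A dominant morphism
of smooth irreducible complex varieties induces a homomorphism of fundamental
groups whose image has finite index. Hence $\rho(\Pi)$ has finite index in
$\Gamma_3$, and the proposition applies again with $\Gamma=\rho(\Pi)$. The image
of $\widetilde\mu$ is invariant under $\rho(\Pi)$ and projects onto
$\ct(S)/\rho(\Pi)$, so it is all of $\ct(S)$.

Up to the finite group ${\rm Aut}(X)$, the functions on $X$ that are
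topologically equivalent to $f$ are given by the points of finitely many fibres
of $\mu$. This proves the assertion on dimensions. \QED

\section{Coverings with equal ramification indices}
To apply Theorem~\ref{main} one needs a topological covering to start from.

\begin{lemma}\label{cycles}
Let $g\geq2$, $d>b\geq2$ and $n(b-1)=2d+2g-2$. Then the symmetric group on $d$
letters contains $n$ cycles of length $b$ which have product $1$ and generate a
transitive subgroup.
\end{lemma}

\begin{proof}
Put $r:=\lceil(d-1)/(b-1)\rceil\geq2$. Since $n(b-1)>2(r-1)(b-1)$, one has
$n\geq2r-1$. Note that if $n$ is odd, then $b$ is odd.

Suppose that $n\geq2r$. Choose $b$-cycles $\gamma_1,\dots,\gamma_r$ generating a
transitive group, and take the sequence
$\gamma_1,\gamma_1^{-1},\dots,\gamma_r,\gamma_r^{-1}$. It can be lengthened by
two by appending $\gamma_1,\gamma_1^{-1}$. If $b$ is odd, it can be lengthened
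by one by replacing $\gamma_1$ with $\gamma_1^2,\gamma_1^{-1}$. In this way the
length $n$ is reached.

Suppose that $n=2r-1$. Then $d=1+(r-1)(b-1)+j$, where $j:=(b-1)/2-g$, and
$j\geq1$ by the definition of $r$. Start with the triple
$(\gamma,\gamma,\gamma^{-2})$, where $\gamma$ is a cycle of length $2g+1$, and
let $x$ be a letter moved by $\gamma$. For a new letter $y$, one may replace two
cyclically consecutive terms $\gamma',\gamma''$ of the triple by
$\gamma'(x\,y),\,(x\,y)\gamma''$. This lengthens both cycles by one and keeps
the product equal to $1$. Doing so $j$ times for each of the three pairs of
terms gives three $b$-cycles acting transitively on $b+j$ letters. Finally
append $r-2$ pairs of mutually inverse $b$-cycles, each moving $x$ and $b-1$ new
letters.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem 2.}
(i) Define $d$ by $n(b-1)=2d+2g-2$. Since $n\geq15g-4$, one has $d>b$. The
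cycles of Lemma~\ref{cycles} are the monodromy of a pure covering of genus $g$,
to which Theorem~\ref{main} applies with $k=1$.

(ii) Here $n=d+g-1\geq15g-4$. A transitive group generated by $3$-cycles is the
alternating group, so it suffices to realize $\theta$. For a function $h$ with
only triple critical points $x_i$, put
$\theta_h:=\co(\sum x_i)\otimes h^*\co(-1)$. This is a theta characteristic by
the Riemann--Hurwitz formula. Lift each $3$-cycle in the monodromy of $h$ to an
element of order $3$ in the spin double cover of $A_d$. The product of these
lifts is $\pm1$, and is called the lifting invariant. Fried \cite{fried} proved
that both signs occur whenever $n\geq d\geq5$. Serre \cite{serre} proved that,
for fixed $d$ and $n$, the two signs correspond to the two parities of
$\theta_h$. Hence there is a pure covering $f:S\to\pline$ of degree $d$, with
only triple points, whose theta characteristic has the same parity as $\theta$.

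Theta characteristics correspond to spin structures on the underlying surface.
As $\widetilde H$ is connected, all of its points define the same spin structure
on $S$. The mapping class group acts transitively on the spin structures of a
given parity, see \cite{johnson}. So there is a homeomorphism $\varphi:X\to S$
carrying $\theta$ to this spin structure. The function
$h=\psi\circ f\circ\varphi'$ of Theorem~\ref{main} then satisfies
$\theta_h\simeq\theta$. \QED

\medskip
Part (i) says that every curve of genus $g\geq 2$ is the underlying space of a
finite covering of an orbifold $(\pline,ba_1+\dots+ba_n)$, where one can take
$n\leq15g-3$ whatever the weight $b$. Lifting this covering to a cyclic
uniformization of the orbifold gives

\begin{corollary}
Let $b\geq2$. Every curve $X$ of genus $g\geq2$ is the quotient by $\Z/b$ of a
connected finite \'etale covering of a curve
$C:\ v^b=\prod_{i=1}^n(z-a_i)^{m_i}$, with $n\leq15g-3$ and all $m_i$ prime
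to $b$.
\end{corollary}

\begin{proof}
Let $n$ be the even one of the numbers $15g-4$ and $15g-3$. Let $h$ be given by
Theorem~\ref{triple}(i), with finite critical values $a_i$. Take half of the
$m_i$ equal to $1$ and the others equal to $b-1$. Then $C\to\pline$ is totally
ramified over the $a_i$ and unramified elsewhere. Let $Y$ be the normalization
of $X\times_{\pline}C$. The local degrees of $h$ over the $a_i$ are $1$ and $b$,
so $Y\to C$ is \'etale. The map $Y\to X$ is cyclic of degree $b$. Since
$\deg h>b$, there is a non-critical point of $h$ over $a_1$, and $Y\to X$ is
totally ramified over it. Hence $Y$ is connected.
\end{proof}

\section{Final remarks}
The coefficient $15$ in (\ref{bound}) is probably not optimal, but it cannot be
lowered below $4$. Indeed, on a hyperelliptic curve of genus $g\geq3$ every
function of degree $g$ factors through the hyperelliptic map, by the
Castelnuovo--Severi inequality. So such a curve has no pure function with
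$n=4g-2$ critical points, all of index two.

The term $k$ in (\ref{bound}) comes from Lemma~\ref{twopoints}, whose proof uses
the symmetry between the two colliding points. I do not know whether this term
can be removed.

In all the above the critical values are free to move. Over
$\overline{\mathbb Q}$ one may try to fix them as well. Buonerba \cite{buonerba}
has shown that every curve over $\overline{\mathbb Q}$ has a function with three
critical values and with indices in $\{1,2,3,4,6\}$. The methods of this article
do not decide whether, for a given $b$, all these curves are underlying spaces
of coverings of a single orbifold $(\pline,ba_1+\dots+ba_n)$.

\begin{thebibliography}{99}
\bibitem{acgh} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris,
\textit{Geometry of algebraic curves}, Vol.~I, Springer, 1985.

\bibitem{acg} E.~Arbarello, M.~Cornalba, P.~Griffiths,
\textit{Geometry of algebraic curves}, Vol.~II, Springer, 2011.

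\bibitem{ap} M.~Artebani, G.~P.~Pirola, Algebraic functions with even
monodromy, Proc. Amer. Math. Soc. \textbf{133} (2005), 331--341.

\bibitem{buonerba} F.~Buonerba, Belyi maps with bounded ramification and
universal curves, arXiv:2612.27302.

\bibitem{eh} D.~Eisenbud, J.~Harris, Divisors on general curves and cuspidal
rational curves, Invent. Math. \textbf{74} (1983), 371--418.

\bibitem{fmnp} G.~Farkas, R.~Moschetti, J.~C.~Naranjo, G.~P.~Pirola,
Alternating Catalan numbers and covers with triple ramification,
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021).

\bibitem{fried} M.~D.~Fried, Alternating groups and moduli space lifting
invariants, Israel J. Math. \textbf{179} (2010), 57--125.

\bibitem{fkk} M.~Fried, E.~Klassen, Y.~Kopeliovich, Realizing alternating groups
as monodromy groups of genus one covers, Proc. Amer. Math. Soc. \textbf{129}
(2001), 111--119.

\bibitem{fv} M.~Fried, H.~V\"olklein, The inverse Galois problem and rational
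points on moduli spaces, Math. Ann. \textbf{290} (1991), 771--800.

\bibitem{fulton} W.~Fulton, Hurwitz schemes and irreducibility of moduli of
algebraic curves, Ann. of Math. \textbf{90} (1969), 542--575.

\bibitem{johnson} D.~Johnson, Spin structures and quadratic forms on surfaces,
J. London Math. Soc. (2) \textbf{22} (1980), 365--373.

\bibitem{mv} K.~Magaard, H.~V\"olklein, The monodromy group of a function on a
general curve, Israel J. Math. \textbf{141} (2004), 355--368.

\bibitem{rauch} H.~E.~Rauch, Weierstrass points, branch points, and moduli of
Riemann surfaces, Comm. Pure Appl. Math. \textbf{12} (1959), 543--560.

\bibitem{schroer} S.~Schr\"oer, Curves with only triple ramification,
Ann. Inst. Fourier \textbf{53} (2003), 2225--2241.

\bibitem{serre} J.-P.~Serre, Rev\^etements \`a ramification impaire et
th\^eta-caract\'eristiques, C. R. Acad. Sci. Paris S\'er. I \textbf{311} (1990),
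547--552.
\end{thebibliography}

\end{document}
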